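\documentclass[11pt]{amsart}
\usepackage{geometry,amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\tM}{\widetilde M}

\title[Localization at zero Lyapunov exponent]{Localization at zero Lyapunov exponent for Gevrey quasi-periodic Schr\"odinger operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct one-frequency Schr\"odinger operators with smooth potentials which are uniformly localized on a set of energies where the Lyapunov exponent is zero. This set carries all but an arbitrarily small part of the density of states, and the eigenfunctions obey any prescribed sub-exponential bound. Such potentials exist exactly for the frequencies with $\beta(\alpha)=0$. For almost every frequency they exist in each Gevrey class $G^\nu$ with $\nu<1/2$, and in none with $\nu>1/2$. The construction also shows that positivity of the Lyapunov exponent at large coupling fails for a non-constant Gevrey potential.
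\end{abstract}
\maketitle

\section{Introduction}
Let $\alpha$ be irrational and let $v:\T\to\R$ be smooth. This paper concerns the operators
\[
(H_{v,\alpha,\theta}u)_n=u_{n+1}+u_{n-1}+v(\theta+n\alpha)u_n
\]
on $\ell^2(\Z)$. We write $L_v$ for the Lyapunov exponent and $\cN_v$ for the density of states measure. By Kotani theory \cite{Ko}, the set $\{L_v=0\}$ determines the absolutely continuous spectrum. We ask whether this set can also carry point spectrum for typical phases.

\subsection{Localization and the Lyapunov exponent}
For a Diophantine frequency and a small potential it cannot. The cocycle is then almost reducible, as Eliasson \cite{El} proved in the analytic class, and Chavaudret \cite{Ch} and Li \cite{Li} in Gevrey classes. The spectrum is purely absolutely continuous even in finite smoothness \cite{Cai}. Li also obtained eigenfunctions with sub-exponential decay, but for the dual operator, whose hopping is itself sub-exponential.

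Beyond the perturbative regime, Avila's global theory \cite{Av1} divides the zero set of $L_v$, for analytic $v$, into subcritical and critical energies. The former give absolutely continuous spectrum \cite{Av2}. The critical energy conjecture of Avila-Jitomirskaya-Marx \cite{AJM}, which they verified for the extended Harper's model, says that the latter give singular continuous spectrum. Together these amount to a principle: \emph{for almost every phase, eigenvalues occur only where the Lyapunov exponent is positive}. We show that this principle is false for Gevrey potentials, even at the golden mean.

Put $\beta(\alpha)=\limsup_{n\to\infty}-\frac1n\ln|n\alpha|_\T$, and write $\alpha\in\mathrm{DC}(\gamma,\tau)$ if $|n\alpha|_\T\ge\gamma n^{-\tau}$ for all $n\ge1$. A \emph{decay rate} is a function $W$ on the non-negative integers with $W(0)=0$ and $\sqrt n\le W(n)=o(n)$. The Gevrey spaces $G^\nu_r$ are recalled in section 2.1.

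\begin{theorem}\label{main}
Assume $\beta(\alpha)=0$. Let $\epsilon>0$ and let $W$ be a decay rate. There exist $v\in C^\infty(\T,\R)$ and a compact set $Z\subset\R$ with $\cN_v(Z)>1-\epsilon$ such that:
\begin{enumerate}
\item[(i)] $L_v(E)=0$ for all $E\in Z$.
\item[(ii)] For every $\theta\in\T$ and $E\in Z$, each polynomially bounded solution of $H_{v,\alpha,\theta}u=Eu$ has a center $n_*$ with
\[
|u_n|\le e^{-W(|n-n_*|)}|u_{n_*}|,\qquad n\in\Z.
\]
In particular the spectrum in $Z$ is pure point.
\item[(iii)] For a.e.\ $\theta$, the operator $H_{v,\alpha,\theta}$ has infinitely many eigenvalues in $Z$.
\end{enumerate}
If $\alpha\in\mathrm{DC}(\gamma,\tau)$ and $\nu<1/(1+\tau)$, then $v$ can be chosen in $\bigcap_{r>0}G_r^\nu$.
\end{theorem}

To our knowledge, these are the first smooth quasi-periodic Schr\"odinger operators with almost sure point spectrum at zero Lyapunov exponent. We make no claim about the spectral type outside $Z$.

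\subsection{Sharpness}
Almost every $\alpha$ is of \emph{Roth type}, that is, Diophantine with every exponent $\tau>1$. For these frequencies Theorem \ref{main} covers all $\nu<1/2$. Both this threshold and the arithmetic assumption are optimal.

\begin{theorem}\label{sharp}
Suppose $L_v(E)=0$, and let $\theta\in\T$.
\begin{enumerate}
\item[(i)] If $\beta(\alpha)>0$ and $v$ is Lipschitz, then $E$ is not an eigenvalue of $H_{v,\alpha,\theta}$.
\item[(ii)] If $\alpha$ is of Roth type and $v\in G_r^\nu$ with $\nu>1/2$, then no non-zero solution of $H_{v,\alpha,\theta}u=Eu$ is $O(e^{-|n|^\sigma})$ for any $\sigma>0$.
\end{enumerate}
\end{theorem}

Part (i) is a known form of Gordon's lemma \cite{Go,AYZ}. Part (ii) follows the large deviation method of \cite{GS,BJ,Kl}. The case $\nu=1/2$ is not treated.

\subsection{Large coupling}
Herman \cite{He} and Sorets-Spencer \cite{SS} proved that $L_{\lambda v}>0$ at all energies when $v$ is a non-constant trigonometric polynomial, respectively analytic function, and $\lambda$ is large. Klein \cite{Kl} extended this to Gevrey potentials and Diophantine frequencies under a transversality condition. Wang-You \cite{WY2} showed that positivity is not an open property in the smooth topology. We show that the large coupling theorem itself fails if transversality is dropped.

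\begin{theorem}\label{large}
The potential $v$ of Theorem \ref{main} can be chosen with the following further property. For a sequence of couplings $\lambda\to\infty$, conclusions (i)--(iii) hold for $\lambda v$ on a compact set of positive $\cN_{\lambda v}$-measure.
\end{theorem}

\subsection{Discontinuity of the Lyapunov exponent}
Over Diophantine rotations, the Lyapunov exponent is continuous in $G^\nu$ for $\nu>1/2$ \cite{Kl,CGYZ}. Discontinuity in the cocycle was found by Wang-You \cite{WY1} in $C^\infty$, and by Ge-Wang-You-Zhao \cite{GWYZ} for $\nu<1/2$. Recently Xu-Zhang \cite{XZ} obtained discontinuity in the energy for Gevrey potentials. Such discontinuities can account for most of the states.

\begin{theorem}\label{disc}
Under the assumptions of Theorem \ref{main}, and with the same regularity, there is a potential $v$ such that $L_v$ is discontinuous at each point of a set of $\cN_v$-measure greater than $1-\epsilon$.
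\end{theorem}

\subsection{Structure of the paper}
The idea is to prescribe the eigenvalue $E(\theta)$ of the state centered at the origin. It will be a staircase which is infinitely flat on a Cantor set of nearly full measure. Each flattening lowers the Lyapunov exponent. On each step of the staircase we flatten strongly whenever the decay already established allows it. This keeps the states localized and uses up the whole exponent.

Prescribing eigenvalues and solving for the potential goes back to Craig \cite{Cr} and P\"oschel \cite{Po}. Induction on shrinking resonant sets is due to Fr\"ohlich-Spencer-Wittwer \cite{FSW} and Young \cite{Yo}. Flat tangencies are used to lower the exponent in \cite{WY1,WY2,GWYZ}. Here this must be done for uncountably many energies at once, while producing their eigenfunctions.

Section 2 collects the tools, section 3 constructs the resonant sets, and section 4 constructs the potential. The theorems are proved in sections 5--7.

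\section{Preliminaries}

\subsection{Gevrey functions}
As in \cite{Li}, $G_r^\nu$ consists of the functions with $\sum_k|\hat f(k)|e^{r|2\pi k|^\nu}<\infty$. If $\sup|f^{(m)}|\le C^{m+1}(m!)^{s'}$ with $s'<1/\nu$, then $f\in G_r^\nu$ for every $r$.

Fix $s\in(1,2)$. For $\kappa\ge0$ put
\[
|f|_{\kappa,\theta}=\sum_{m\ge0}\frac{\kappa^m|f^{(m)}(\theta)|}{(m!)^s},\qquad
[f]_{\kappa,\theta}=|f|_{\kappa,\theta}-|f(\theta)|,\qquad
\|f\|_\kappa=\sup_\theta|f|_{\kappa,\theta}.
\]
For $\kappa=0$ only values are involved, and we only require $f$ to be continuous. By Leibniz's rule, the jets at $\theta$ of finite norm form a Banach algebra. Thus, omitting subscripts,
\begin{equation}\label{alg}
|(f+g)^{-1}|\le\frac{|f^{-1}|}{1-|f^{-1}||g|}\quad\text{if }|f^{-1}||g|<1,
\qquad [e^f]\le|e^{f(\theta)}|(e^{[f]}-1).
\end{equation}
Also $[f]_{\kappa',\theta}\le(\kappa'/\kappa)[f]_{\kappa,\theta}$ for $\kappa'\le\kappa$.

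Fix a non-decreasing function $\psi$ on $\R$ with $\|\psi\|_1<\infty$, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. The next lemma joins two very different heights while controlling both the function and its reciprocal.

\begin{lemma}\label{step}
There is $c>0$ such that for $k\ge1$, $\kappa\le ck^{1-s}$ and all $x$,
\[
[\psi]_{\kappa,x}\le\tfrac1{200},\qquad |e^{-k\psi}|_{\kappa,x}\le1.01,\qquad [e^{k\psi}]_{\kappa,x}\le\tfrac1{100}e^k.
\]
\end{lemma}
\begin{proof}
Let $y=\min(\psi(x),1-\psi(x))$. The Landau-Kolmogorov inequality, applied to $\psi$ on $(-\infty,x]$ and to $1-\psi$ on $[x,\infty)$, gives for $m\ge1$
\[
|\psi^{(m)}(x)|\le C_my^{2-s}\le C_mk^{s-1}(y+1/k).
\]
Use this for $m\le m_0=\lceil1/(s-1)\rceil$. The remaining terms of $[\psi]_{\kappa,x}$ sum to at most $\kappa^{m_0}\|\psi\|_1\le c\|\psi\|_1/k$. Hence $[k\psi]_{\kappa,x}\le10^{-3}(1+ky)$ if $c$ is small. The three bounds follow from this and \eqref{alg}.
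\end{proof}

\subsection{Cocycle and density of states}
Let $\cA_n(\theta)$ be the $n$-step transfer matrix at energy $E$, so that $L_v(E)=\lim\frac1n\int\ln\|\cA_n\|$. We use three standard facts.
\begin{itemize}
\item $\frac1n\sup_\theta\ln\|\cA_n(\theta)\|\to L_v(E)$, see \cite{Fu}.
\item The Thouless formula: $0\le L_v(E)=\int\ln|E-E'|\,d\cN_v(E')$, where $\cN_v$ is the average over $\theta$ of the spectral measure of $\delta_0$.
\item Schnol's theorem: spectral measures are carried by the energies which admit a non-zero polynomially bounded solution.
\end{itemize}

\subsection{Return times}
Put
\[
r_j=4^{-j},\qquad \rho_j=\min\{m\ge1:|m\alpha|_\T\le r_j\},\qquad \cJ=\{j:\rho_j>\rho_{j-1}\}.
\]
The set $\cJ$ is infinite. If $\beta(\alpha)=0$ then $j=o(\rho_j)$. If $\alpha\in\mathrm{DC}(\gamma,\tau)$ then $\rho_j\ge(\gamma4^j)^{1/\tau}$.

\begin{lemma}\label{return}
We have $r_j\rho_j\le1$ and $\sum_{m\in\cJ,\,m\le j}\rho_m\le4\rho_j$. For $j\in\cJ$ we have $r_j\rho_j\ge1/8$. If $a\ge\rho_j/2$, an arc $I$ contains at most $6a(|I|+1/\rho_j)$ of any $a$ consecutive points of an orbit.
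\end{lemma}
\begin{proof}
Each $\rho_j$ is a continued fraction denominator of $\alpha$. Thus $\rho_j$ consecutive points are more than $\max(r_j,1/(2\rho_j))$ apart. This gives the first claim, and the last one follows by covering the $a$ points with at most $3a/\rho_j$ such blocks. The denominators at least double every two steps, which gives the second claim. For $j\in\cJ$ we have $4r_j\ge|\rho_{j-1}\alpha|_\T>1/(2\rho_j)$.
\end{proof}

\subsection{Decimation}
Let $V$ be a complex function on $\T$, and consider the tridiagonal matrix $\lambda^{-1}\Delta+V(\theta+n\alpha)$, where $(\Delta u)_n=u_{n+1}+u_{n-1}$. Call an integer interval \emph{regular} if the restriction of this matrix to its interior is invertible. Intervals of length one are regular. Eliminating the interior by a Schur complement subtracts an amount from the diagonal entry at each endpoint, and leaves a hopping between the endpoints.

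Let $m_a^+$ and $m_a^-$ be the amounts subtracted at $0$ by the intervals $[0,a]$ and $[-a,0]$. Let $t_a$ be the hopping of $[0,a]$. Then
\begin{equation}\label{det}
t_a=\pm(\lambda P_a)^{-1},\qquad P_a=\det(\Delta+\lambda V)|_{[1,a-1]},\qquad P_1=1.
\end{equation}

Let $C$ be a finite union of arcs. A \emph{$C$-site} is an integer $n$ with $\theta+n\alpha\in C$. A \emph{$C$-bond} is the interval between two consecutive $C$-sites. For $\theta\in C$, let $[-a',0]$ and $[0,a]$ be the bonds at $0$. If they are regular, set
\[
M_C=m_a^++m_{a'}^-,\qquad g_C=V-M_C,\qquad t_C=t_a.
\]
Derivatives of these quantities in $\theta$ are always taken with $a,a'$ frozen. We write $M_C[V]$ to show the dependence on $V$. If $n^-<n<n^+$ are consecutive $C$-sites, the two bonds are regular, and $(\lambda^{-1}\Delta+V)u=0$ on $(n^-,n^+)$, then
\begin{equation}\label{reduced}
t_C(\theta+n^-\alpha)u_{n^-}+g_C(\theta+n\alpha)u_n+t_C(\theta+n\alpha)u_{n^+}=0.
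\end{equation}

\begin{lemma}\label{decim}
Let $0=n_0<\dots<n_l=a$ be consecutive $C$-sites with regular bonds. Let $t^{(i)}$ and $g^{(i)}$ denote $t_C$ and $g_C$ at $n_i$. Suppose that, in the norm $|\cdot|_{\kappa,\theta}$,
\[
|t^{(i)}|\le\eta/8\quad(0\le i<l),\qquad |1/g^{(i)}|\le2/\eta\quad(0<i<l).
\]
Then $[0,a]$ is regular, and in the same norm
\[
\frac{4|t_a|}{\eta}\le\prod_{i=0}^{l-1}\frac{4|t^{(i)}|}{\eta},\qquad
|m_a^+-m_{n_1}^+|\le\frac{4|t^{(0)}|^2}{\eta}.
\]
The same holds to the left of $0$.
\end{lemma}
\begin{proof}
We may assume $l\ge2$. Eliminate the interiors of the bonds, and then the sites $n_{l-1},\dots,n_1$. The pivots are $d_{l-1}=g^{(l-1)}$ and $d_i=g^{(i)}-(t^{(i)})^2/d_{i+1}$. By \eqref{alg} and induction, $|1/d_i|\le4/\eta$. Finally $t_a=\pm\prod t^{(i)}/\prod d_i$ and $m_a^+-m_{n_1}^+=(t^{(0)})^2/d_1$.
\end{proof}

\section{The resonant sets}
Fix a large integer $j_0$, and put
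\[
w_j=r_j/j^2,\qquad\zeta_j=r_{j_0}/j^2,\qquad\omega_j=\zeta_jw_j/10.
\]
We construct a tree. A node $b$ has a level $j\ge j_0$ and two disjoint closed arcs $J_b,S_b$ with $|S_b|=\zeta_j|J_b|$. The staircase will go up on $J_b$ and come down on $S_b$. Put $C_b=J_b\cup S_b$.

The root has level $j_0$. Its arc $J$ is $[w_{j_0},1-w_{j_0}]$, and its arc $S$ is centered at $0$. Let $p$ be a node of level $j$, and let $x_p$ be the center of $S_p$. Its \emph{cut points} are the endpoints of $J_p$, the points of $r_{j+1}\Z$, and
\begin{equation}\label{poles}
x_p+m\alpha,\qquad |m|<\rho_{j+1}/2.
\end{equation}
Remove their open $w_j$-neighborhoods from $J_p$. The remaining components of length at least $w_j$ are the arcs $J_b$ of the children of $p$. The arc $S_b$ is concentric with the image of $J_b$ under the decreasing affine map of $J_p$ onto $S_p$. It is contained in this image.

Let $\Theta$ be the compact set of points which lie in an arc $J_b$ at every level. Delete the nodes for which $J_b$ misses $\Theta$. Each $\theta\in\Theta$ determines a branch $(b_j)_{j\ge j_0}$ with $\theta\in J_{b_j}$.

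\begin{lemma}\label{tree}
We have $|\Theta|\to1$ as $j_0\to\infty$. If $b$ has level $j>j_0$, then:
\begin{enumerate}
\item[(i)] $10\omega_j\le|S_b|\le|J_b|\le r_j$;
\item[(ii)] $b$ has between one and eight children, whose sets are disjoint and at distance at least $10\omega_j$ from $\T\setminus C_b$;
\item[(iii)] every $C_b$-bond has length at least $\rho_j/2$.
\end{enumerate}
Moreover, if $\varepsilon_j\ge0$ and $\sum_{j\in\cJ}\varepsilon_j=\infty$, then
\begin{equation}\label{diverge}
\sum_{j\in\cJ}\varepsilon_j\rho_j|J_{b_j}|=\infty\qquad\text{for a.e. }\theta\in\Theta.
\end{equation}
\end{lemma}
\begin{proof}
The points \eqref{poles} are more than $r_{j+1}$ apart. So $J_p$ contains at most $1+|J_p|/r_{j+1}$ of them. If there are $X_j$ nodes of level $j$, the cut points divide their arcs into at most $2X_j+2/r_{j+1}$ pieces. By induction $X_j\le4/r_j$, and there are at most $4/r_{j+1}$ pieces. Each piece loses length at most $3w_j$, so the total loss at this level is at most $48/j^2$. This proves the first claim.

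Below the root, $J_p$ lies inside one cell of $r_j\Z$. It contains at most three points of $r_{j+1}\Z$ and four points \eqref{poles}. The rest of (i) and (ii) is immediate from the definitions.

By (i), a return from $J_b$ to $J_b$ or from $S_b$ to $S_b$ takes at least $\rho_j$ steps. If $p$ is the parent of $b$, then $|S_p|\le w_{j-1}$. Hence for $|m|<\rho_j/2$ the arc $S_b+m\alpha$ lies in a removed neighborhood. This proves (iii).

The arcs $J_b$ of level $j$ shorter than $cr_j$ have total length at most $4c$. If $Y\subset\Theta$ and $|Y|>0$, taking $c=|Y|/8$ gives $\int_Y|J_{b_j}|\,d\theta\ge r_j|Y|^2/16$. By Lemma \ref{return}, the series \eqref{diverge} has infinite integral over every such $Y$. So it diverges almost everywhere.
\end{proof}

For $b$ of level $j>j_0$, let $C_b'$ and $C_b''$ be the sets of points at distance at least $\omega_j$ and $2\omega_j$, respectively, from $\T\setminus C_b$. For the root put $C_b''=\T$. From now on $p$ denotes the parent of $b$.

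\section{The inductive scheme}

\subsection{Parameters}
Enlarging $W$, we may assume that it is increasing and concave, hence subadditive. Choose non-decreasing positive integers $k_j\to\infty$ such that
\[
\sum_jk_jr_j<\infty,\qquad k_1+\dots+k_j=o(\rho_j).
\]
This is possible because $j=o(\rho_j)$. In the Diophantine case take $k_j=\lceil4^{\sigma j}\rceil$, choosing $\sigma<1/\tau$ and $s$ so that
\begin{equation}\label{index}
s+s^2/\sigma<1/\nu.
\end{equation}
Next choose $\varepsilon_i\downarrow0$ so slowly that $\sum_{i\in\cJ}\varepsilon_i=\infty$ and
\begin{equation}\label{eps}
\varepsilon_i\ge\sum_{m\ge i}k_mr_m+\sup_{j\ge i}\frac{k_1+\dots+k_j}{\rho_j}+\sup_{a\ge\rho_i/2}\frac{W(a)}a.
\end{equation}
In particular $\varepsilon_j\rho_j\ge j$. Put $Q=1000$ and $K=60\ln Q+2$. Take $j_0$ so large that $|\Theta|-r_{j_0}>1-\epsilon/2$ and $\delta:=20e^{-j_0}\le1/(32Q)$.

\smallskip\noindent\emph{Times and heights.}
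The construction runs in steps $n=0,1,\dots$. The children of the root are born at time $0$. A node $b$ born at time $n_b$ receives a \emph{lifetime} $\ell_b\ge1$, and its children are born at time $n_b+\ell_b$. Put
\[
\eta_b=Q^{-n_b},\qquad\eta_b^+=Q^{-\ell_b}\eta_b.
\]

\smallskip\noindent\emph{Couplings.}
Fix a density point $\theta_*$ of $\Theta$. The nodes of its branch are \emph{passive}, and all others are \emph{active}. An active node with a passive parent is a \emph{seed}. Passive nodes and seeds of level $j>j_0$ have lifetime $k_j$, so their heights are known in advance. For the seeds $b$ of level $j$ choose $\lambda_j$ with
\begin{equation}\label{coupling}
\frac4{\lambda_j\eta_b}\le e^{-K\varepsilon_j-j-2W(1)}.
\end{equation}
Then $\lambda_j\to\infty$. A seed of level $j$ and all its descendants use the coupling $\lambda=\lambda_j$.

For active $b$, write $M_b,g_b,t_b$ for the quantities of section 2.4 with $C=C_b$, and speak of $b$-sites and $b$-bonds. For a passive node we use $C=\T$ instead. Then every integer is a site, $M=0$, $g=V$ and $t=1/\lambda$, where $\lambda$ is the coupling of the seed under consideration.

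\smallskip\noindent\emph{Lifetimes.}
Some active nodes will be declared \emph{strong} when they are born, see \eqref{rate}. Fix a set $\cD$ of nodes which contains the children of its members. Except in section 6, it is the set of all nodes. For $b$ of level $j$ put
\begin{equation}\label{life}
\ell_b=\begin{cases}k_j+\lfloor\varepsilon_j\rho_j\rfloor&\text{if }j\in\cJ,\ b\in\cD,\text{ and $p$ is strong},\\ k_j&\text{otherwise.}\end{cases}
\end{equation}
By Lemma \ref{return}, $\ell_b\le C4^j$, and along every branch
\begin{equation}\label{sumlife}
\sum_{j_0<m\le j}\ell_{b_m}=o(\rho_j).
\end{equation}

\smallskip\noindent\emph{Radii.}
Let $j(n)$ be the largest $j>j_0$ with $\sum_{j_0<m<j}k_m\le n$. Nodes born by time $n$ have level at most $j(n)$. Put
\[
\kappa_n=c_1\,4^{-s^2j(n)}.
\]
Since $s^2>s$, we can fix $c_1>0$ so small that Lemma \ref{step} applies at radius $\kappa_n$ to every copy of $\psi$ rescaled to a width at least $\omega_{j(n)+1}$, for all $k$ with $1\le k\le\ell_b\ln Q$ and all $b$ born by time $n$.

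\subsection{The staircase and the counterterm}
A \emph{riser} over $b$ is a rescaled copy of $\psi$, of width $\omega_j$ where $j$ is the level of $b$, which starts at the center of $J_b$ or $S_b$. Begin with the function on $\T$ which starts from the value $0$, goes up by a riser of height $2$ in each $J_b$ of level $j_0+1$, and goes down by a riser of height $2$ in each corresponding $S_b$. Give the $i$-th of these nodes the energy $E_b=2i-1$.

When a node $b$ of level $j$ with $B$ children is born, replace the current function on $C_b$ by $E_b+f_b$. Reading $J_b$ from left to right, and $S_b$ from right to left, $f_b$ does the following and is otherwise constant.
\begin{enumerate}
\item It equals $-\eta_b$ until it enters $C_b''$.
\item On the next interval of length $\omega_j$ it equals $-\eta_b^{1-\psi}(B\eta_b^+)^\psi$, with $\psi$ rescaled to this interval.
\item It goes up by a riser of height $2\eta_b^+$ over each child.
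\item On the last interval of length $\omega_j$ in $C_b''$ it equals $(B\eta_b^+)^{1-\psi}\eta_b^\psi$.
\end{enumerate}
The $i$-th child receives the energy $E_b+(2i-1-B)\eta_b^+$, which is the middle of its riser. The replacement changes nothing outside $C_b''$. Let $F_n$ be the smooth function obtained after all births up to time $n$.

\begin{lemma}\label{stairs}
We have $\|F_n-F_{n-1}\|_{\kappa_n}\le3Q^{-n}$. If $n=n_b$, then $|F_n-E_b|\le\eta_b$ on $C_b$, and
\[
|(F_n-E_b)^{-1}|_{\kappa_n,\theta}\le1.1/\eta_b\qquad(\theta\in C_p''\setminus C_b'').
\]
\end{lemma}
\begin{proof}
Both $f_b$ and the centered riser it replaces are bounded by $\eta_b$. By Lemma \ref{step}, both satisfy $[\,\cdot\,]\le\eta_b/100$. This gives the first two claims.

Outside the intervals (2) and (4) of $p$, we have $|F_n(\theta)-E_b|\ge\eta_b$ and $[F_n]\le\eta_b/100$. On those intervals, Lemma \ref{step} gives $|(F_n-E_p)^{-1}|\le1.01/(B\eta_b)$, while $|E_b-E_p|\le(B-1)\eta_b$ and $B\le8$. In both cases \eqref{alg} gives the bound.
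\end{proof}

We want $v-M_b$ to follow the staircase. Since return times jump, $M_b$ must first be smoothed. Let $b$ be active of level $j$, and let $q=\lceil1/\omega_j\rceil$. The functions $\varphi_l(\theta)=\psi(q\theta-l+1)-\psi(q\theta-l)$ form a partition of unity on $\T$. Let $a_l^\pm$ be the least $a\ge1$ with $l/q\pm a\alpha\in C_b'$. On $C_b$ put
\[
\tM_b=\sum_l\varphi_l\,\bigl(m^+_{a_l^+}+m^-_{a_l^-}\bigr).
\]
For passive $b$ put $\tM_b=0$. Let $\chi_b$ equal $1$ on $C_b''$ and $0$ outside $C_b'$, with copies of $\psi$ in between. Define
\begin{equation}\label{iteration}
\begin{gathered}
\cM_n[v]=\sum_{b\text{ active},\ n_b\le n}\chi_b\bigl(\tM_b[v-E_b]-\tM_p[v-E_p]\bigr),\\
v_0=F_0,\qquad v_{n+1}=F_{n+1}+\cM_n[v_n].
\end{gathered}
\end{equation}
The sum telescopes. If $b$ is the deepest node born by time $n$ with $\theta\in C_b$, then, as jets at $\theta$,
\begin{equation}\label{telescope}
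\cM_n[v]=\chi_b\tM_b[v-E_b]+(1-\chi_b)\tM_p[v-E_p].
\end{equation}

For $0\le\kappa\le\kappa_{n_b}$ consider the ball of complex functions
\[
\cB_b(\kappa)=\{V:\|V-(v_{n_b}-E_b)\|_\kappa\le\eta_b/10\},
\]
and let $\frac12\cB_b(\kappa)$ be the concentric ball of half the radius. For active $b$ of level $j$ put
\begin{equation}\label{rate}
T_b=\frac{4|t_b[V]|_{\kappa,\theta}}{\eta_b},\qquad R_b=\inf\frac1a\ln\frac1{T_b}.
\end{equation}
Here $a$ is the length of the bond starting at $\theta$. The infimum is over $\kappa\le\kappa_{n_b}$, $V\in\cB_b(\kappa)$ and $\theta\in C_b$. We call $b$ \emph{strong} if $R_b\ge K\varepsilon_j$. This depends only on $v_{n_b}$, so it is known before \eqref{life} is applied to the children of $b$.

\subsection{The inductive step}
\begin{proposition}\label{induction}
The construction is well defined, the $v_n$ are real and smooth, and
\begin{equation}\label{increment}
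\|v_n-v_{n-1}\|_{\kappa_n}\le4Q^{-n}\qquad(n\ge1).
\end{equation}
Let $b$ have level $j>j_0$, let $\kappa\le\kappa_{n_b}$, and let $V\in\cB_b(\kappa)$. Then:
\begin{enumerate}
\item[(a)] $|1/g_p|_{\kappa,\theta}\le1.5/\eta_b$ at every $p$-site outside $C_b''$, and $|g_p(\theta)|\le2\eta_b$ on $C_b$.
\item[(b)] If $b$ is active, every $b$-bond is regular. A bond of length $a$ satisfies
\[
\frac{4|t_b|_{\kappa,\theta}}{\eta_b^+}\le e^{-2\varepsilon_ja}\le\min\bigl(e^{-j},e^{-2W(a)}\bigr).
\]
\item[(c)] On $C_b$ we have $|M_b-M_p|_{\kappa,\theta}\le e^{-j}\eta_b$ and $|\tM_b-M_b|_{\kappa,\theta}\le e^{-j}\eta_b^+$.
\item[(d)] For $\theta\in C_b$ and $V,V'\in\frac12\cB_b(\kappa)$, we have $|\tM_b[V]-\tM_b[V']|_{\kappa,\theta}\le\delta\|V-V'\|_\kappa$.
\end{enumerate}
\end{proposition}

\begin{proof}
Assume \eqref{increment} up to time $n$, and (a)--(d) for the nodes born before time $n$. We prove (a)--(d) for a node $b$ born at time $n$, and then \eqref{increment} at time $n+1$.

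If $d$ is a node other than the root and $n_d\le m\le n$, then $\|v_m-v_{n_d}\|_{\kappa_m}\le4\eta_d/(Q-1)$. The energies of the descendants of $d$ lie within $7\eta_d/(Q-1)$ of $E_d$. Hence
\begin{equation}\label{nested}
v_m-E_d\in\tfrac12\cB_d(\kappa),\qquad
\cB_b(\kappa)\subset\tfrac12\cB_d(\kappa)\ \text{ if $d$ is a proper ancestor of $b$}.
\end{equation}
So all earlier estimates remain available.

\smallskip\emph{Proof of (a).}
Let $\theta\in C_p''$. By \eqref{telescope}, $v_n=F_n+\tM_p[v_{n-1}-E_p]$ as jets at $\theta$. The last term is zero if $p$ is passive. Therefore
\begin{align*}
g_p[V]-(F_n-E_b)={}&(V-v_n+E_b)+\bigl(\tM_p[v_{n-1}-E_p]-\tM_p[V]\bigr)\\
&+\bigl(\tM_p[V]-M_p[V]\bigr).
\end{align*}
By \eqref{increment}, and (c), (d) for $p$, this has norm at most $(\frac1{10}+12\delta+e^{1-j})\eta_b\le\eta_b/8$. Lemma \ref{stairs} and \eqref{alg} give both claims on $C_p''$. At a $p$-site outside $C_p''$, statements (a) and (c) for $p$ give $|1/g_p|\le2/\eta_p\le1.5/\eta_b$.

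\smallskip\emph{Proof of (b).}
The $p$-sites inside a $b$-bond lie outside $C_b$. By (a), and by (b) for $p$ or \eqref{coupling}, Lemma \ref{decim} applies with $\eta=\eta_b$. So the bond is regular. If $b$ is a seed, the lemma gives $T_b\le(4/(\lambda_j\eta_b))^a$, and $b$ is strong. Otherwise it gives
\[
T_b\le\prod_{p\text{-bonds}}Q^{\ell_p}T_p.
\]
Let $b_i,\dots,b_j=b$ be consecutive active nodes. Iterate this inequality, and count the $b_m$-bonds in a $b$-bond with Lemma \ref{return}. We obtain
\begin{equation}\label{key}
\ln T_b\le\sum_{b_i\text{-bonds}}\ln T_{b_i}
+12a\ln Q\sum_{i\le m<j}\ell_{b_m}\Bigl(|J_{b_m}|+\frac1{\rho_j}\Bigr).
\end{equation}
The same bound holds for $\ln(Q^{\ell_b}T_b)$ if $m=j$ is included in the last sum.

Take for $b_i$ the last strong node on the path from the seed to $b$. The first sum is at most $-K\varepsilon_ia$. In the second sum, the terms $k_m$ contribute at most $\varepsilon_i$, by \eqref{eps}. The extra term in \eqref{life} can occur only for $m=i$ and $m=i+1$. Each time it contributes at most $\varepsilon_m\rho_m(r_m+1/\rho_j)\le2\varepsilon_i$. Hence
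\begin{equation}\label{budget}
\ln(Q^{\ell_b}T_b)\le(-K+60\ln Q)\varepsilon_ia=-2\varepsilon_ia\le-2\varepsilon_ja.
\end{equation}
The last inequality in (b) follows from $a\ge\rho_j/2$ and \eqref{eps}.

\smallskip\emph{Proof of (c).}
We may assume that $b$ is active. The first bound comes from the application of Lemma \ref{decim} just made, since $|t_p|\le e^{1-j}\eta_b/4$. With (a), it gives $|1/g_b|\le2/\eta_b$ on $C_b\setminus C_b''$.

Let $\theta\in C_b\cap\operatorname{supp}\varphi_l$, so that $|\theta-l/q|\le\omega_j$. Then $a_l^+$ is a $b$-site, and no $b$-site strictly between $0$ and $a_l^+$ lies in $C_b''$. Apply Lemma \ref{decim} with $C=C_b$ and $\eta=\eta_b$. It shows that $[0,a_l^+]$ is regular, and that $m^+_{a_l^+}$ differs from the corresponding term of $M_b$ by at most $e^{-2j}\eta_b^+/4$. The same holds on the left. Since $\sum_l|\varphi_l|_{\kappa,\theta}\le2$, the second bound follows. This also shows that $\chi_b\tM_b[V]$ is well defined, and smooth when $V$ is smooth.

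\smallskip\emph{Proof of (d).}
The two differences in (c) are holomorphic in $V\in\cB_b(\kappa)$. By Cauchy's estimate, each is $20e^{-j}$-Lipschitz on $\frac12\cB_b(\kappa)$. Sum over the ancestors, using \eqref{nested}. The total is at most $20e^{-j}+20\sum_{i>j_0}e^{-i}\le\delta$.

\smallskip\emph{Proof of \eqref{increment}.}
Write
\[
v_{n+1}-v_n=(F_{n+1}-F_n)+(\cM_n-\cM_{n-1})[v_n]+\bigl(\cM_{n-1}[v_n]-\cM_{n-1}[v_{n-1}]\bigr),
\]
with $\cM_{-1}=0$. The first term has norm at most $3Q^{-n-1}$. At each point the second involves at most one node born at time $n$. By (c) and (d), its norm is at most $20\delta Q^{-n}$. By \eqref{telescope} and (d), the third has norm at most $12\delta Q^{-n}$. Since $32\delta\le1/Q$, the induction is complete.
\end{proof}

By \eqref{increment}, $v_n$ converges uniformly to a real function $v$, and
\[
\sup|v^{(m)}|\le C(m!)^s\sum_{n\ge0}Q^{-n}\kappa_n^{-m}.
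\]
Since $k_j\to\infty$, we have $j(n)=o(n)$. So the series converges and $v\in C^\infty$. In the Diophantine case $\kappa_n\ge c(1+n)^{-s^2/\sigma}$, and the right side is at most $C^{m+1}(m!)^{s+s^2/\sigma}$. By \eqref{index}, $v\in G^\nu_r$ for every $r$.

\section{Proof of Theorems \ref{main} and \ref{large}}
For $\theta\in\Theta$ with branch $(b_j)$, let $E(\theta)=\lim E_{b_j}$. Then
\begin{equation}\label{window}
|E(\theta)-E_{b_j}|\le8\eta_{b_{j+1}}\qquad(j>j_0).
\end{equation}
The energy of a node $b$ differs from those of its siblings by at least $2\eta_b$. So $E(\cdot)$ is continuous and injective on $\Theta$.

Fix $\theta\ne\theta_*$, and let $\lambda$ be the coupling of its seed. Put $V=v-E(\theta)$. As in \eqref{nested}, $V\in\cB_{b_j}(0)$ for every $j>j_0$. Thus Proposition \ref{induction} applies, at any phase $x$, to the equation
\begin{equation}\label{eigen}
H_{\lambda v,\alpha,x}u=\lambda E(\theta)u.
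\end{equation}

\begin{lemma}\label{local}
For every $x$, each polynomially bounded solution of \eqref{eigen} satisfies the bound in Theorem \ref{main}(ii). For $x=\theta$ there is such a solution with $u_0=1$.
\end{lemma}
\begin{proof}
Let $[l,l']$ be a $b_j$-bond with $b_j$ active, and let $u$ solve \eqref{eigen} in its interior. Each interior site $n$ is a $p$-site but not a $b$-site, for some active node $b$ of the branch of level at most $j$. The adjacent $p$-sites $n^\pm$ lie in $[l,l']$. By \eqref{reduced}, Proposition \ref{induction}(a),(b) and \eqref{coupling},
\[
|u_n|\le\max_\pm e^{-2W(|n-n^\pm|)}|u_{n^\pm}|.
\]
Iterate this. Either we reach an endpoint, or the iteration never stops and $u_n=0$. Since $W$ is increasing and subadditive,
\begin{equation}\label{maximum}
|u_n|\le\max\bigl(e^{-W(n-l)}|u_l|,\ e^{-W(l'-n)}|u_{l'}|\bigr).
\end{equation}

Now let $u$ be a polynomially bounded solution on $\Z$. Suppose that no integer is a $b_j$-site for all $j$. Then each $n$ lies in bonds whose endpoints tend to $\pm\infty$, and \eqref{maximum} gives $u=0$. Otherwise let $n_*$ be such an integer. By Lemma \ref{tree}(iii), the lengths of the two bonds at $n_*$ tend to infinity. Then \eqref{maximum} gives the required bound.

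For $x=\theta$, the origin is a $b_j$-site for all $j$. Let $u^{(j)}$ equal $1$ at the origin, vanish at the two adjacent $b_j$-sites, and solve the equation inside both bonds. By \eqref{maximum}, $|u_n^{(j)}|\le e^{-W(|n|)}$. The error in the equation at the origin is $\lambda g_{b_j}(\theta)$, which tends to zero by Proposition \ref{induction}(a). Any pointwise limit along a subsequence is the required solution.
\end{proof}

Let $Y\subset\Theta$ be a compact set whose points all have coupling $\lambda$, and let $\phi_\theta$ be the normalized eigenfunction just obtained. For a fixed $x$, the visits $x+n\alpha\in Y$ give distinct eigenvalues of $H_{\lambda v,\alpha,x}$. Hence
\begin{equation}\label{mass}
\cN_{\lambda v}(\lambda E(Y))\ge\int_\T\sum_n1_Y(x+n\alpha)|\phi_{x+n\alpha}(-n)|^2\,dx=|Y|.
\end{equation}

\begin{lemma}\label{zero}
For a.e.\ $\theta\in\Theta$ whose branch meets $\cD$, we have $L_{\lambda v}(\lambda E(\theta))=0$.
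\end{lemma}
\begin{proof}
Let $\theta\ne\theta_*$ be a density point of $\Theta$ satisfying \eqref{diverge}. Put $E=\lambda E(\theta)$ and $L=L_{\lambda v}(E)$.

By the Thouless formula, $\int_0^1\cN_{\lambda v}([E-t,E+t])\,dt/t<\infty$. By \eqref{window} and \eqref{mass}, the measure in this integral is at least $|\Theta\cap J_{b_j}|$ when $b_j$ is active and $16\lambda\eta_{b_{j+1}}\le t\le16\lambda\eta_{b_j}$. This range has logarithmic length $\ell_{b_j}\ln Q$. Since $\theta$ is a density point,
\begin{equation}\label{finite}
\sum_j\ell_{b_j}|J_{b_j}|<\infty.
\end{equation}

We claim that $\liminf_jR_{b_j}\ge L$. Fix an active node $d=b_i$. Let
\[
\Phi(x)=\ln\frac{\eta_d}{4|t_d[V](x)|}\quad(x\in C_d),\qquad \Phi(x)=0\quad(x\notin C_d).
\]
The $d$-bonds have bounded length. So $\Phi$ is bounded and piecewise continuous, by \eqref{det} and Proposition \ref{induction}(b). Its Birkhoff averages therefore converge uniformly.

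On $C_d$ we have $|g_d|\le3\eta_d$ and $|t_d|\le\eta_d$. By \eqref{reduced}, the maximum of a solution over two consecutive $d$-sites grows by a factor at most $4\eta_d/|t_d|$ across each bond. Between the sites we have \eqref{maximum}. Consequently
\begin{equation}\label{upper}
L\le\int_\T\Phi+|C_d|\ln16.
\end{equation}

Next, $\kappa_n\to0$, so \eqref{increment} gives
\[
\sup_x[v_n]_{\kappa_n,x}\le C\sum_{m\le n}\frac{\kappa_n}{\kappa_m}Q^{-m}\longrightarrow0.
\]
Thus, as $j\to\infty$, the jet at $x$ of any $V'\in\cB_{b_j}(\kappa)$ tends in the norm $|\cdot|_{\kappa,x}$ to the constant $V(x)$. This is uniform in $x$, $V'$ and $\kappa\le\kappa_{n_{b_j}}$. By \eqref{det}, the quantity $\ln T_d$ computed with $V'$ tends uniformly to $-\Phi$.

Now use \eqref{key} and \eqref{sumlife}. The lengths of the $b_j$-bonds tend to infinity, so
\[
\liminf_{j\to\infty}R_{b_j}\ge\int_\T\Phi-12\ln Q\sum_{m\ge i}\ell_{b_m}|J_{b_m}|.
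\]
Letting $i\to\infty$ and using \eqref{finite} and \eqref{upper} proves the claim.

If $L>0$, it follows that $b_j$ is strong for all large $j$. By \eqref{life}, $\ell_{b_j}\ge\varepsilon_j\rho_j$ for all large $j\in\cJ$. Then \eqref{diverge} contradicts \eqref{finite}.
\end{proof}

Let $\Theta_j$ be the part of $\Theta$ lying in the seeds of level $j$. Then $|\Theta_{j_0+1}|>1-\epsilon/2$. Since $\theta_*$ is a density point, $|\Theta_j|>0$ for infinitely many $j$. For each such $j$ choose a compact set $Y_j\subset\Theta_j$ of positive measure on which the conclusion of Lemma \ref{zero} holds, with $|Y_{j_0+1}|>1-\epsilon$.

Put $Z_j=\lambda_jE(Y_j)$. By \eqref{mass}, $\cN_{\lambda_jv}(Z_j)\ge|Y_j|$. For the potential $\lambda_jv$, conclusion (i) is Lemma \ref{zero}. Conclusion (ii) follows from Lemma \ref{local} and Schnol's theorem. Conclusion (iii) holds because almost every orbit visits $Y_j$ infinitely often. The potential $\lambda_{j_0+1}v$ therefore satisfies both theorems. \qed

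\section{Proof of Theorem \ref{disc}}
For each node $b$ with $|\Theta\cap J_b|>0$, choose a descendant $b'$ with $|\Theta\cap J_{b'}|>0$. Take these descendants so deep that $\sum|J_{b'}|<\epsilon/2$. Let $\cD$ consist of the nodes $b'$ and their descendants, and run the construction. Put $\lambda=\lambda_{j_0+1}$.

The density points $\theta$ of $\Theta$ which lie in $\Theta_{j_0+1}$ and whose branch avoids $\cD$ have measure greater than $1-\epsilon$. Along such a branch all lifetimes equal $k_j$. So \eqref{budget} holds with $b_i$ the seed. By \eqref{det}, $|P_a|\ge\lambda^{-1}e^{2\varepsilon_{j_0+1}a}$ for arbitrarily long bonds. Up to sign $P_a$ is an entry of a transfer matrix, so $L_{\lambda v}(\lambda E(\theta))>0$ by section 2.2.

On the other hand, every $J_{b_j}$ contains a subset of $\Theta$ of positive measure whose branches meet $\cD$. By Lemma \ref{zero}, $\lambda E(\theta)$ is a limit of zeros of $L_{\lambda v}$. The theorem follows from \eqref{mass}. \qed

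\section{Proof of Theorem \ref{sharp}}
For (i), let $0<\beta'<\beta(\alpha)$, and take $q\to\infty$ with $|q\alpha|_\T\le e^{-\beta'q}$. Since $\sup\|\cA_n\|=e^{o(n)}$, telescoping shows that $\cA_{2q}(\theta)-B^2$ and $\cA_{-q}(\theta)-B^{-1}$ tend to zero, where $B=\cA_q(\theta)$. By the Cayley-Hamilton theorem, $\max(|B^{-1}x|,|Bx|,|B^2x|)\ge|x|/2$ for every vector $x$. So no non-zero solution tends to zero at both ends.

For (ii), we may assume $\nu<1$. Put
\[
h_n=\ln\|\cA_n\|,\qquad U(n)=\sup_\T h_n,\qquad I(n)=\int_\T h_n.
\]
Since $\|\cA_n^{-1}\|=\|\cA_n\|$, it suffices to prove $U(n)=O(n^\sigma)$ for every $\sigma\in(0,1)$. Fix $\sigma$. The constants below depend only on $v,E,\alpha,\sigma$.

\begin{lemma}\label{deviation}
There is $\vartheta\in(0,1)$ with the following property. Suppose that $N$ is large, that $N^\sigma\le\Gamma\le CN$, and that $U(k)\le\Gamma(k/N)^\sigma$ for $k\le N$. Then $U(n)-I(n)\le C\Gamma N^{-\vartheta}$ for all $n\le N$.
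\end{lemma}

The proof is in Appendix A. We also use the avalanche principle of \cite{GS}, in the form of \cite[Proposition 2.42]{DK}. If $B_0,\dots,B_{k-1}\in\mathrm{SL}(2,\R)$ satisfy $\|B_i\|\ge X$ and $\|B_{i+1}B_i\|\ge Y\|B_{i+1}\|\|B_i\|$, and $XY$ exceeds an absolute constant, then
\[
\Bigl|\ln\|B_{k-1}\cdots B_0\|+\sum_{i=1}^{k-2}\ln\|B_i\|-\sum_{i=0}^{k-2}\ln\|B_{i+1}B_i\|\Bigr|\le\frac{Ck}{(XY)^2}.
\]

Suppose that $U(n)/n^\sigma$ is unbounded. Rounding its record times up to even integers, we find arbitrarily large even $N_0$ with
\[
\mu N_0:=U(N_0)\ge N_0^\sigma,\qquad U(k)\le(1+o(1))\,\mu N_0(k/N_0)^\sigma\quad(k\le N_0).
\]
By subadditivity, Lemma \ref{deviation} applies to every $N\ge N_0$, with $\Gamma=3\mu N$. Put $D(n)=(I(2n)-I(n))/n$ and $c_0=1-2^{-\sigma}$. The lemma gives $D(N_0/2)\ge(2c_0-o(1))\mu$.

Suppose that $n\ge N_0/2$ and $D(n)\ge c_0\mu$. By the lemma and Markov's inequality, $h_n$ and $h_{2n}$ are within $c_0\mu n/10$ of their means outside a set of measure $Cn^{-\vartheta}$. Let $3\le k\le4n^{\vartheta/2}$. Outside a set of measure $Ckn^{-\vartheta}$, the avalanche principle applies to $B_i=\cA_n(\theta+in\alpha)$, with $\ln(XY)\ge c_0\mu n/2$. On the exceptional set its left side is $O(k\mu n)$. Integrating, we get
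\[
I(kn)=knD(n)+O(\mu n).
\]
Apply this with $k=\lceil n^{\vartheta/2}\rceil$ and with $2k$. For $n'=kn$, both $D(n')$ and $I(n')/n'$ equal $D(n)+O(\mu n^{-\vartheta/2})$.

Iterate from $n=N_0/2$. The errors sum to $o(\mu)$ as $N_0\to\infty$, so the assumption $D(n)\ge c_0\mu$ persists. In the limit $L_v(E)\ge c_0\mu>0$, a contradiction. \qed

\appendix
\section{Proof of Lemma \ref{deviation}}
Put $\xi=(1-\nu)/\nu<1$. Truncate the Fourier series of $v$ at degree $C\Gamma^{1/\nu}$. The error on $\T$ is at most $e^{-3\Gamma}$, and the truncation is bounded by a constant on the strip $|\operatorname{Im}\theta|\le y:=c\Gamma^{-\xi}$. Let $\cA_n'$ be its transfer matrices. Telescoping and induction on $n\le N$ give $\|\cA_n'-\cA_n\|\le2Ne^{-\Gamma}\le1$ on $\T$. Thus $h=\ln\|\cA_n'\|$ is subharmonic, $0\le h\le CN$ on the strip, and $|h-h_n|\le1$ on $\T$.

Let $\hat h_t(l)$ be the Fourier coefficients of $h(\cdot+it)$. The function $t\mapsto\hat h_t(0)$ is convex. So its slope, and hence the Riesz mass of $h$, is $O(N/y)$ on $|t|\le3y/4$. Solving $(\partial_t^2-4\pi^2l^2)\hat h_t(l)=\widehat{(\Delta h)}_t(l)$ on this interval, where $\Delta$ is now the planar Laplacian, gives
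\[
|\hat h_t(l)|\le\frac{CN}{y|l|}\qquad(l\ne0,\ |t|\le y/2).
\]

Let $\eta=\sigma(1-\xi)/3$, $R=\lceil N^{1-\eta}\rceil$ and $w=\frac1R\sum_{k<R}h(\cdot+k\alpha)$. Majorize $w$ by the harmonic function with the same boundary values on $|\operatorname{Im}\theta|\le y/N$. This gives
\[
\sup_\T w-\hat h_0(0)\le C+\sum_{l\ne0}\frac{CN}{y|l|}\,\frac{e^{-2\pi|l|y/N}}{R\,|l\alpha|_\T}
\le C+\frac{CN^{1+\eta}}{yR}\le C\Gamma N^{-\eta}.
\]
Here we used $N/y\le CN^2$ and the Roth condition, in the form $\sum_{m\le l<2m}|l\alpha|_\T^{-1}\le Cm^{1+\eta/2}$.

Finally, the cocycle identity gives $|h_n(\theta+k\alpha)-h_n(\theta)|\le2U(k)$. Hence $|w-h_n|\le1+2\Gamma(R/N)^\sigma$ on $\T$. The lemma follows with $\vartheta=\sigma\eta$. \qed

\end{document}
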